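\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,thm-restate,hyperref}
\usepackage[margin=1.25in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem*{convention}{Convention}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\op}[1]{\operatorname{#1}}

\begin{document}
\title{Dehn Fillings and Aspherical Homology Spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Using drilling and a generalized Dehn filling, we prove that every closed smooth manifold of odd dimension has the homology, with all local coefficients, of a closed smooth aspherical manifold.
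This answers a question of Kan and Thurston in odd dimensions.
We deduce that aspherical integral homology $n$-spheres exist whenever $n\not\equiv2\pmod 4$.
These are exactly the dimensions allowed by the Hopf--Thurston conjecture on Euler characteristics.
\end{abstract}
\maketitle

\section{Introduction}
Every closed $3$-manifold contains a link whose exterior is aspherical with incompressible boundary.
Filling this exterior with knot exteriors in place of solid tori gives an aspherical manifold with the original homology (see \cite{Myers} for a stronger statement).
Dehn filling has since been extended to relatively hyperbolic groups \cite{Osin,GM} and to hyperbolic manifolds of any dimension \cite{FM}, and its effect on cohomology is well understood.
Wang's spectral sequence \cite{Wang} treats group ring coefficients, and Petrosyan and Sun \cite{PS} treat general coefficients.
These results compute the cohomology of a filling once a group pair is given.
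We consider the inverse problem in the case which motivated the theory, that of aspherical manifolds: which cohomology can be produced?

The model for what we want is a theorem of Ratcliffe and Tschantz \cite{RT}.
They obtained aspherical homology $4$-spheres by Dehn filling a hyperbolic link of five tori in $S^4$ found by Ivan\v{s}i\'c \cite{Iv}.
The general question is older.
After proving that every connected space has the homology of an aspherical space, Kan and Thurston asked whether every closed oriented manifold of dimension at least $4$ is homology equivalent to a closed aspherical manifold (\cite[p.~254, Question (ii)]{KT}; see also \cite[Section 5]{LMR}).
The answer is yes in every odd dimension.

\begin{restatable}{theorem}{MainThm}\label{thm: main}
Let $M$ be a compact connected smooth manifold of odd dimension whose boundary components, if any, are aspherical.
Then there are a compact connected smooth aspherical manifold $X$ and a map $g\colon X\to M$ with the following properties.
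\begin{enumerate}
\item The map $g$ induces an isomorphism on homology with coefficients in any local system on $M$.
\item The map $g$ restricts to a diffeomorphism $\partial X\to\partial M$, and each component of $\partial X$ is $\pi_1$-injective in $X$.
\item The bundles $TX$ and $g^*TM$ are isomorphic.
\end{enumerate}
\end{restatable}

Thus, in odd dimensions, asphericity places no restriction on the cohomology ring of a closed manifold, on its cohomology operations, or on its characteristic classes.

\subsection{Homology Spheres}
Taking $M=S^n$ gives aspherical homology spheres of every odd dimension.
The case with boundary also reaches half of the even dimensions.

\begin{restatable}{theorem}{SphereThm}\label{thm: spheres}
If $n\ge1$ and $n\not\equiv2\pmod4$, then there is a closed smooth aspherical $n$-manifold with the integral homology of $S^n$.
If also $n\ge5$, there are infinitely many, with pairwise non-isomorphic fundamental groups.
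\end{restatable}

To our knowledge, no example of dimension at least $5$ was known.
Aspherical \emph{rational} homology spheres were constructed by Szczepa\'nski in odd dimensions \cite{Sz} and by Luo in dimension $4$ \cite{Luo}.
The dimensions missing from our theorems are explained by the following conjecture of Hopf and Thurston.

\begin{conjecture}\label{conj: Hopf}
A closed aspherical manifold $X$ of dimension $2k$ satisfies $(-1)^k\chi(X)\ge0$.
\end{conjecture}

An aspherical homology sphere of dimension $4k+2$ would be a counterexample.
Likewise, Conjecture \ref{conj: Hopf} implies that Theorem \ref{thm: main} fails in every positive even dimension.
We do not determine which even-dimensional manifolds satisfy its conclusion.

\subsection{Duality Pairs}
For long fillings of a relatively hyperbolic duality pair, \cite{Wang} expresses the cohomology of the quotient pair through the homology of the kernel.
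Theorem \ref{thm: main} lets us prescribe a quotient of a Poincar\'e duality pair together with the homology of the kernel.

\begin{cor}\label{cor: duality}
Let $M$ be an oriented $n$-manifold as in Theorem \ref{thm: main}.
There are a $PD(n)$ pair $(G,\mc P)$ of type $F$ (a $PD(n)$ group, if $M$ is closed) and a surjection $G\to\pi_1M$ with kernel $K$ such that
\[
H^*(G,\mc P;A)\cong H^*(M,\partial M;A)\qquad\text{and}\qquad H_*(K;\Z)\cong H_*(\widetilde M;\Z)
\]
for every $\Z\pi_1M$-module $A$.
\end{cor}
\begin{proof}
The pair $(X,\partial X)$ is an Eilenberg--MacLane pair in the sense of \cite{BE}.
Apply part (1) of Theorem \ref{thm: main} with coefficients $\Z\pi_1M$.
The pullback of $\widetilde M$ to $X$ is then connected, and its chain complex is homotopy equivalent over $\Z\pi_1M$ to that of $\widetilde M$.
\end{proof}

For example, a finite group which acts freely and smoothly on an odd-dimensional sphere also acts freely on an aspherical homology sphere of the same dimension.

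\subsection{Earlier Work}
The Kan--Thurston theorem has been proved with finite complexes \cite{BDH}, with locally CAT(0) cube complexes \cite{Leary}, and with CAT(0) duality groups \cite{Kim}.
These constructions do not give closed manifolds.
Hyperbolization \cite{Gromov,DJ} does give closed manifolds, but it adds homology.
Our manifolds have no added homology, but we do not claim that they are nonpositively curved or that their groups are relatively hyperbolic.

Several of our tools are borrowed.
The test for asphericity comes from the theory of Haken $n$-manifolds \cite{FR,DE}.
Lemma \ref{lem: simplex} adapts the inductions in \cite{BDH} and in Gromov's product-with-interval hyperbolization.
Pulling a structure back from a simplex and coning off the boundary follow \cite{DJ,DJW}.
The satellite in Proposition \ref{prop: Bing} is a spun Bing double, familiar from the study of wild Cantor sets \cite{DavEd}, and knot surgery is modeled on \cite{FS}.
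The new point is an induction which combines these tools without ever changing homology.

\subsection{Outline}
Section \ref{sec: prelim} collects facts on cutting, doubling and knot surgery.
In Section \ref{sec: drilling}, we find a system of codimension $2$ submanifolds of $M$ whose strata are all aspherical.
A submanifold of the form $S^1\times Y$ can be drilled out and refilled with a knot exterior times $Y$, and this preserves homology.
In Section \ref{sec: filling}, we use Bing doubling to trade a submanifold for simpler ones.
In Section \ref{sec: main}, we show that in odd dimensions this reduces everything to the case $S^1\times Y$, and we prove the two theorems.

\section{Preliminaries}\label{sec: prelim}

\begin{convention}
Apart from covering spaces, manifolds are smooth and compact.
They need not be connected or orientable.
A manifold is aspherical if each of its components is.
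We write $I$ for a closed interval.
\end{convention}

\subsection{Manifolds with Faces}
A \emph{manifold with faces} is a manifold with corners $N$ whose boundary is covered by finitely many \emph{faces}.
Each face is a union of closed codimension $1$ strata, and a point in a corner of codimension $k$ lies in exactly $k$ faces.
Faces and products of manifolds with faces are manifolds with faces.
A manifold with boundary is regarded as having one face.

A \emph{hypersurface} in $N$ is a two-sided codimension $1$ submanifold $H$ with $\partial H=H\cap\partial N$ which is transverse to all intersections of faces.
Cutting along $H$ gives a manifold $N|H$ with one new face, consisting of two copies of $H$.
We say that $N$ \emph{can be cut into} certain pieces if a finite sequence of cuts yields their disjoint union.

Doubling $N$ along a face removes that face and doubles the others; if the face is empty, we get two copies of $N$.
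Doubling along all the faces in turn gives a closed manifold $R(N)$, which does not depend on the order.
For a hypersurface $H$ in a closed manifold $L$, we put $L_H=R(L|H)$.
There is an evident folding map $L_H\to L$.
If $H\subseteq N$ is a hypersurface and $H'$ is its preimage in $R(N)$, then
\begin{equation}\label{eq: doubles}
R(N|H)=R(N)_{H'},\qquad R(N\times N')=R(N)\times R(N').
\end{equation}

\begin{definition}\label{def: good}
Let $\widetilde N$ be the universal cover of a component of $N$.
A \emph{facet} of $\widetilde N$ is a component of the preimage of a face.
We call $N$ \emph{good} if each such $\widetilde N$ is contractible and each nonempty finite family of pairwise intersecting facets has contractible (in particular, nonempty) intersection.
\end{definition}

\begin{example}
A closed manifold is good if and only if it is aspherical.
A manifold with boundary is good if and only if it is aspherical and its boundary components are aspherical and $\pi_1$-injective.
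A simple convex polytope is good if and only if the nerve of its facets is a flag complex.
\end{example}

\begin{lemma}\label{lem: gluing}
Faces and products of good manifolds are good.
If $N|H$ is good, then so is $N$.
\end{lemma}
\begin{proof}
The first statement is immediate from the definition.
Suppose $N|H$ is good.
Then $\widetilde N$ is a tree of spaces.
Its vertex spaces, which we call blocks, are universal covers of components of $N|H$, and its edge spaces are facets of blocks.
Hence $\widetilde N$ is contractible.

A facet of a block meets each edge space in a connected or empty set, so it continues into at most one facet of each neighboring block.
Since the blocks form a tree, a facet of $\widetilde N$ meets each block in at most one facet, and the blocks it meets span a subtree.
Suppose two facets of $\widetilde N$ intersect in some block and both enter a neighboring block.
By goodness they have a common point on the edge space in between.
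It follows that they intersect in every block which they both meet.

Now take a family of pairwise intersecting facets.
Their subtrees intersect pairwise, so they intersect in a nonempty subtree.
The intersection of the facets lies over this subtree and meets each of its blocks and edge spaces in a contractible set.
It is therefore contractible.
\end{proof}

\subsection{Decorations}

\begin{definition}
A \emph{decoration} of a manifold with faces $N$ is a finite family of codimension $2$ submanifolds $N_j$, each with a framing of its normal bundle, such that $\partial N_j=N_j\cap\partial N$ and the $N_j$ and the faces are in general position.
The index $j$ is a \emph{color} and $N_j$ is its \emph{core}.
The color $j$ \emph{occurs} if $N_j\neq\emptyset$.
\end{definition}

Framings matter only up to homotopy.
Hypersurfaces in a decorated manifold are required to be in general position with the cores and faces.
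Faces, hypersurfaces and cores are decorated by their intersections with the (other) cores.
Products are decorated by the preimages of cores; we form them only when no color occurs in both factors.

Faces and hypersurfaces have collars in which the decoration is a product, so decorated manifolds can be cut, glued and doubled.
Similarly, $N_j$ has a tubular neighborhood $N_j\times D^2$, inducing the given framing, in which the faces and the other cores are products with $D^2$.
Removing the open tube gives the \emph{exterior} $\op{Ext}_jN$, a decorated manifold with the new face $N_j\times S^1$.

\begin{definition}
For a set $J$ of colors, the \emph{$J$-stratum} of $N$ is the undecorated manifold with faces obtained from $\bigcap_{j\in J}N_j$ by taking the exterior of each color not in $J$.
The empty intersection is $N$.
A decorated manifold is \emph{good} if all of its strata are good.
\end{definition}

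\begin{example}\label{ex: discs}
A disc, a bigon and a triangle are not good.
Each becomes good when decorated by an interior point, since its strata are then a point and an annulus.
\end{example}

Applying Lemma \ref{lem: gluing} to each stratum gives the following.

\begin{lemma}\label{lem: decorated gluing}
Faces, cores, exteriors and products of good decorated manifolds are good.
A decorated manifold which can be cut into good pieces is good.
In particular, doubles of good decorated manifolds are good.\qed
\end{lemma}

\subsection{Knot Surgery}
Let $E$ be the exterior of the trefoil.
It is the mapping torus of a diffeomorphism $\varphi$ of the one-holed torus $F$ which is the identity near $\partial F$.
This identifies $\partial E=S^1\times\partial F$ with $S^1\times\partial D^2$.

\begin{definition}
Let $Y$ be closed and let $Y\times S^1\times D^2$ be embedded with codimension $0$ in the interior of $N$.
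Suppose the circles $\{y\}\times S^1\times\{0\}$ are null-homotopic in $N$.
Replacing $Y\times S^1\times D^2$ by $Y\times E$ is a \emph{knot surgery}.
\end{definition}

A knot surgery on $N$ induces one on any manifold containing $N$ with codimension $0$, and on the product of $N$ with any closed manifold.

\begin{lemma}\label{lem: knot surgery}
If $X$ is obtained from $M$ by finitely many knot surgeries, then there is a map $g\colon X\to M$ which is the identity on the boundary and satisfies (1) and (3) of Theorem \ref{thm: main}.
\end{lemma}
\begin{proof}
It suffices to treat one surgery.
Since $D^2$ is contractible, there is a map $h\colon E\to S^1\times D^2$ over $S^1$ which is the identity on a collar of the boundary.
It is an isomorphism on integral homology.
Let $g$ be $\op{id}\times h$ on $Y\times E$ and the identity elsewhere.
Because the circles are null-homotopic, the restriction to $Y\times S^1\times D^2$ of a local system on $M$ is pulled back from $Y$.
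So (1) follows from the K\"unneth theorem and the Mayer--Vietoris sequence.

For (3), it is enough to show that a trivialization of $T(S^1\times D^2)$, restricted to the boundary, extends over $E$.
The associated spin structure on the torus is bounding on $\partial D^2$.
There are two such spin structures.
They are the restrictions of the two spin structures on $E$, since $\partial F$ bounds $F$ and $H^1(E;\Z/2)$ injects into $H^1(\partial E;\Z/2)$.
As $\pi_2SO(3)=0$, there is no further obstruction.
\end{proof}

\subsection{Unfolding}
Call a closed undecorated manifold $L$ \emph{unfoldable} if there is a sequence $L=L_0,\dots,L_m$, with $L_{i+1}=(L_i)_{H_i}$ for some hypersurface $H_i\subseteq L_i$, such that $L_m\cong S^1\times Y$ for a closed manifold $Y$.

\begin{lemma}\label{lem: unfold}
Every closed manifold of odd dimension is unfoldable.
\end{lemma}
\begin{proof}
We induct on the dimension $d$, the case $d=1$ being clear.
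Unfoldable manifolds are closed under disjoint unions and under products with closed manifolds.
Suppose a $d$-manifold with faces $N$ is a product of two factors of positive dimension.
One factor has odd dimension less than $d$, so $R(N)$ is unfoldable.
By \eqref{eq: doubles}, it therefore suffices to cut $L$ into such products and $d$-discs, and to unfold $R(D^d)=S^d$.
The sphere can be cut into the products $S^{d-2}\times D^2$ and $D^{d-1}\times S^1$.

Choose a Morse function $f$ on $L$ with distinct critical values.
After scaling $f$, we may assume that the slabs $\{|f-c|\le1\}$ about the critical values $c$ are disjoint, and that each critical point has a chart $(u,v)\in\R^k\times\R^{d-k}$, with $f=c-|u|^2+|v|^2$, which contains
\[
\Omega=\bigl\{\,\bigl||u|^2-|v|^2\bigr|\le1,\ \ |u||v|\le1\,\bigr\}.
\]
Cut along the levels $c\pm1$ and then along $|u||v|=1$.
For a metric which is Euclidean in the charts, $|u||v|$ is constant along gradient lines.
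So every piece other than the sets $\Omega$ is a product with $I$.
If $k=0$ or $k=d$, then $\Omega$ is a disc.
Otherwise, cut $\Omega$ along $|u|=1/2$ and $|v|=1/2$.
The pieces are $D^k\times D^{d-k}$, $D^k\times S^{d-k-1}\times I$, $S^{k-1}\times D^{d-k}\times I$, and the product of $S^{k-1}\times S^{d-k-1}$ with a pentagon.
\end{proof}

\section{Drilling}\label{sec: drilling}

In this section, we show that every manifold has a good decoration.
Parity plays no role yet.
For a nonempty set $B\subseteq\{0,\dots,r\}$, let $\Delta^B$ be the corresponding face of the simplex $\Delta^r$.
For $u\in\R^{r+1}$ with $\sum_{i\in B}u_i>0$, put
\[
\rho_B(u)=\Bigl(u_j\Big/\sum_{i\in B}u_i\Bigr)_{j\in B}.
\]
This is a point in the affine hull of $\Delta^B$.

\begin{lemma}\label{lem: simplex}
The simplex $\Delta^r$, with its $r+1$ faces, has a good decoration.
It can be chosen so that, near each interior point of each $\Delta^B$, it is the preimage under $\rho_B$ of the induced decoration of $\Delta^B$.
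\end{lemma}
\begin{proof}
For $r\le1$, use the empty decoration.
For $r\ge2$, the hypersurface $u_0+u_1=1/2$ gives a decomposition
\[
\Delta^r=(\Delta^1\times\Delta^{r-1})\cup_{\Delta^1\times\Delta^{r-2}}(\Delta^2\times\Delta^{r-2}).
\]
Decorate $\Delta^{r-1}$ by induction and $\Delta^{r-2}$ as its face.
Decorate the factor $\Delta^2$ by an interior point of a new color.
The two product decorations agree where they meet, and the result is good by Lemma \ref{lem: decorated gluing}.
The maps $\rho_B$ are the projections of a compatible system of collars, so the last condition can be achieved by an isotopy.
\end{proof}

\begin{prop}\label{prop: standard}
Fix $r$.
Every smoothly triangulated manifold with boundary $N$ of dimension less than $r$ has a good decoration, called \emph{standard} and determined up to isotopy by the triangulation, with the following properties.
\begin{enumerate}
\item A standard decoration of $N$ induces standard decorations of $\partial N$ and of the double of $N$.
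If $N$ is closed and the hypersurface $H$ is a subcomplex, it induces a standard decoration of $N|H$.
\item If $N$ is closed and aspherical, then $N\times[0,1]$ has a good decoration which is empty near $N\times\{0\}$ and standard on $N\times\{1\}$.
\end{enumerate}
\end{prop}
\begin{proof}
We will cut $N$ into products of simplices and dual cells, and pull back a fixed decoration of $\Delta^r$ given by Lemma \ref{lem: simplex}.

\emph{Coordinates.}
Pass to the barycentric subdivision, and give the barycenter of a $j$-simplex type $j$.
The result is a flag complex in which $\partial N$ is full.
Let $x_j$ be the sum of the barycentric coordinates of the vertices of type $j$, and put $x=(x_0,\dots,x_r)$.
On a simplex with vertices of types $a$ and $b$, let $\partial_{ab}$ be the constant vector field with $\partial_{ab}x=e_a-e_b$.
The field $V_{ab}=x_ax_b\partial_{ab}$, extended by zero, is continuous on $N$ and tangent to every simplex.

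Call a map $y\colon N\to\R^{r+1}$ \emph{$\eta$-close} if it is smooth on each simplex and
\[
|y-x|<\eta,\qquad |V_{ab}(y-x)|<\eta\quad\text{for all }a,b.
\]
This is a convex condition.
Smooth $\eta$-close maps exist for every $\eta>0$.
Indeed, $x$ is Lipschitz while $V_{ab}$ and $V_{ab}x$ are continuous.
So the mollifications of $x$ in a chart converge locally uniformly to $x$, and their $V_{ab}$-derivatives converge locally uniformly to $V_{ab}x$.
Patch these together with a fixed partition of unity, working in the double if $N$ has boundary.

Put $\epsilon=1/(4r+4)$ and $f_j=y_j-\epsilon$, where $y$ is $\eta$-close, and write $f=(f_0,\dots,f_r)$.
Given $q\in N$, let $S=\{j:f_j(q)\ge0\}$.
If $\eta<\epsilon/2$, then $\sum_{j\in S}f_j(q)\ge1/2$ and $x_j(q)\ge\epsilon/2$ for $j\in S$.
On the span of the $\partial_{ab}$ with $a,b\in S$, the differential of $(f_j)_{j\in S}$ is within $O(\eta)$ of the standard isomorphism onto the sum-zero hyperplane of $\R^S$.
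The vector $(f_j(q))_{j\in S}$ is nonnegative, so its angle with this hyperplane is bounded below.
Hence, for $\eta$ small in terms of $r$ alone,
\begin{equation}\label{eq: submersion}
\rho_S\circ f\ \text{ is a submersion at $q$ on every simplex containing $q$.}
\end{equation}
Fix such an $\eta$ and a smooth $\eta$-close map $y$.

\emph{Chambers.}
By \eqref{eq: submersion}, the hypersurfaces $\{f_j=0\}$ are in general position, both in $N$ and in each simplex.
They cut $N$ into the chambers
\[
C_B=\{f_j\ge0\text{ for }j\in B,\ \ f_j\le0\text{ for }j\notin B\},\qquad B\neq\emptyset.
\]
Also by \eqref{eq: submersion}, the map $\rho_B\circ f\colon C_B\to\Delta^B$ is a submersion, and it remains one on every intersection of the faces $C_B\cap\partial N$ and $C_B\cap\{f_j=0\}$, $j\notin B$.
Ehresmann's theorem gives an isomorphism $C_B\cong\Delta^B\times\Phi_B$ of manifolds with faces, where $\Phi_B$ is the fiber.

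We claim that $\Phi_B$ is good.
For a set of types $Z$ disjoint from $B$, let $C_{B,Z}$ be the part of $C_B$ where $f_j=0$ for all $j\in Z$.
Property \eqref{eq: submersion} holds along the segment from $x$ to $y$.
So, for each simplex $\sigma$, the set $C_{B,Z}\cap\sigma$ is diffeomorphic to the corresponding set for $y=x$.
That set is a convex polytope, which is nonempty exactly when $\sigma$ has a face with set of types $B\cup Z$.
For a simplex $\tau$ with these types, the sets $C_{B,Z}\cap\sigma$ with $\sigma\supseteq\tau$ are contractible and closed under intersection, so their union is contractible.
These unions are the components of $C_{B,Z}$.
The same reasoning applies in $\partial N$.

Thus the components of $\Phi_B$ are contractible and correspond to the simplices $\tau$ with set of types $B$.
In each of them, every nonempty intersection of facets is contractible.
The nerve of the facets is the link of $\tau$ in $N$, with the link of $\tau$ in $\partial N$ coned off if $\tau\subseteq\partial N$.
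This is a flag complex, which proves the claim.

\emph{The decoration.}
Decorate $C_B$ by pulling back the decoration of $\Delta^B$.
By the last condition of Lemma \ref{lem: simplex}, these decorations fit together smoothly.
Each $\Delta^B\times\Phi_B$ is now good, so $N$ is good.
Two choices of $y$ are joined by a segment, and so give isotopic decorations.

Closeness is inherited by $\partial N$ and $N|H$, and \eqref{eq: submersion} shows that $H$ is in general position with the cores.
On the double we may average $y$ to make it symmetric.
This proves (1).

For (2), regard $N\times(0,1]$, with second coordinate $s$, as the cone on $N$ minus its apex.
Give the apex the unused type $r$, and take $y_r=0$.
The coordinates of the cone are $x'=sx+(1-s)e_r$, and we put $y'=sy+(1-s)e_r$.
The vector fields of the cone are
\[
V'_{ab}=sV_{ab},\qquad V'_{ar}=s(1-s)x_a\,\partial_s+(1-s)\sum_bV_{ab}\qquad(a,b<r).
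\]
So $y'$ is $\eta$-close to $x'$ if $y$ is chosen close enough to $x$.
The argument above now applies to every chamber of $N\times[0,1]$ except
\[
C_{\{r\}}=\{s\max\nolimits_jy_j\le\epsilon\},
\]
which is undecorated and homeomorphic to $N\times I$.
One of its faces is $N\times\{0\}$.
The components of the other faces are disjoint from this one, have contractible or empty intersections, and have the triangulation of $N$ as their nerve.
Since $N$ is aspherical and covers of flag complexes are flag, this chamber is good as well.
\end{proof}

\begin{cor}\label{cor: drilling}
\begin{enumerate}
\item A manifold with aspherical boundary has a good decoration whose cores miss the boundary.
\item If $L$ is closed and $\dim L+1<r$, then any two standard decorations of $L$ are the ends of a good decoration of $L\times[0,1]$.
\end{enumerate}
\end{cor}
\begin{proof}
For (1), take a standard decoration and attach the collar from Proposition \ref{prop: standard}(2).
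For (2), extend the two triangulations over $L\times[0,1]$.
This is possible because any smooth triangulation of the boundary of a manifold extends to the manifold \cite[Theorem 10.6]{Munkres}.
\end{proof}

\section{Dehn Filling}\label{sec: filling}

We now remove the colors of a decoration one at a time.
The tube around a core will be replaced by a manifold of the following kind.

\begin{definition}\label{def: filling}
A \emph{filling} of a closed decorated manifold $L$ is a decorated manifold with boundary $W$ such that
\begin{itemize}
\item $\partial W=L\times S^1$ as decorated manifolds,
\item every color which occurs in $W$ occurs in $L$, and
\item after forgetting the decorations, $W$ is obtained from $L\times D^2$ by finitely many knot surgeries.
\end{itemize}
\end{definition}

Inserting a filling changes the other cores, and may change their homology.
What we keep under control is the following measure of complexity.

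\begin{definition}\label{def: class}
For odd $d\ge1$, let $\mc C_d$ be the smallest class of good decorated manifolds with faces which satisfies the following rules.
\begin{enumerate}
\item[(C1)] If $A$ is good and undecorated, of odd dimension at most $d$, and $Y$ is any good decorated manifold, then $A\times Y\in\mc C_d$.
\item[(C2)] A finite disjoint union of members of $\mc C_d$ is in $\mc C_d$.
\item[(C3)] If $N|H\in\mc C_d$, then $N\in\mc C_d$.
\item[(C4)] If $N$ is good and its double along some face is in $\mc C_d$, then $N\in\mc C_d$.
\end{enumerate}
\end{definition}

Note that $\mc C_d\subseteq\mc C_{d+2}$ and that members of $\mc C_d$ can have arbitrarily large dimension.
Cutting along a fiber shows that $E\in\mc C_1$.

\begin{lemma}\label{lem: class}
\begin{enumerate}
\item The class $\mc C_d$ is closed under taking cores, exteriors, doubles along faces, and products with good decorated manifolds.
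\item Every good decorated manifold of odd dimension at most $d$ is in $\mc C_d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Taking a core, an exterior or a product preserves the form (C1), and commutes with disjoint unions, cutting and doubling.
A double of $N$ can be cut into two copies of $N$.
This proves (1).

For (2), induct on the number of colors which occur.
If there are none, use (C1) with $Y$ a point.
Otherwise, cut $N$ into $\op{Ext}_jN$ and $N_j\times D^2$, where $D^2$ is decorated by its center.
Both $\op{Ext}_jN$ and $N_j$ lie in $\mc C_d$ by induction, and the decorated disc is good.
\end{proof}

Next, we describe the clasp used in Bing doubling.
Realize the Borromean rings in $S^3=\R^3\cup\{\infty\}$ as the ellipses
\[
\{z=0,\ x^2+y^2/4=1\},\quad\{x=0,\ y^2+z^2/4=1\},\quad\{y=0,\ z^2+x^2/4=1\}.
\]
The exterior of the first ring is a solid torus, and its half $z\ge0$ is a cylinder $D^2\times[-1,1]$.
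The other two rings meet this cylinder in arcs $t_-$ and $t_+$.
We choose coordinates so that $t_\pm$ has endpoints $\{p_1,p_2\}\times\{\pm1\}$.
Let $P$ be the pair of pants obtained from $D^2$ by removing discs about $p_1$ and $p_2$.
Let $T$ be the exterior of $t_-\cup t_+$ in the cylinder.
It has three faces: the outer annulus, the pair of annuli around the arcs, and $P\times\{\pm1\}$.

\begin{lemma}\label{lem: clasp}
The undecorated manifold $T$ lies in $\mc C_1$.
\end{lemma}
\begin{proof}
The planes $x=0$ and $y=0$ cut $T$ into four balls, each with nine facets.
Three facets meet at the origin, three meet at $\infty$, and three lie along the rings.
All nonempty intersections of facets are contractible.
The nerve is the boundary of a triangular prism with its three squares coned off, which is flag.
So $T$ is good.

The double of $T$ along $P\times\{\pm1\}$ is the exterior of the Borromean rings.
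This link is the closure of the homogeneous braid $(\sigma_1\sigma_2^{-1})^3$, and so it is fibered \cite{Stallings}.
Cutting along a fiber gives the product of $I$ with a good surface.
Now apply (C1), (C3) and (C4).
\end{proof}

\begin{prop}\label{prop: Bing}
Let $H$ be a hypersurface in a closed decorated manifold $L$, and leave $D^2$ undecorated.
There is an embedding of decorated manifolds from $L_H\times D^2$ into the interior of $L\times D^2$ whose projection to $L$ is homotopic to the folding map.
The closure $U(L,H)$ of its complement can be cut into $(L|H)\times P$ and $H\times T$.
\end{prop}
\begin{proof}
Use a decorated collar to write $L=(L|H)\cup(H\times[-1,1])$.
The submanifold
\[
\bigl((L|H)\times\{p_1,p_2\}\bigr)\cup\bigl(H\times(t_-\cup t_+)\bigr)\subseteq L\times D^2
\]
is a copy of $L_H$.
Frame it by the standard frame of $D^2$ at $p_1$ and by a reflected frame at $p_2$.
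Each arc returns to the end of the cylinder at which it starts, so these frames extend along it.
The resulting tubes around the points and arcs give the embedding.
All cores are pulled back from $L|H$ or from $H$, so the embedding respects decorations.
The description of the complement follows by cutting along $H\times P\times\{\pm1\}$.
\end{proof}

\begin{prop}\label{prop: eliminate}
Suppose that every closed member of $\mc C_d$ has a filling in $\mc C_d$.
Let $N$ be a good decorated manifold with boundary whose cores are closed and lie in $\mc C_d$.
Then finitely many knot surgeries turn $N$ into a good undecorated manifold $X$.
If $N\in\mc C_e$ for some $e\ge d$, then $X$ can be chosen in $\mc C_e$.
\end{prop}
\begin{proof}
Choose a color $j$ which occurs, and a filling $W\in\mc C_d$ of $N_j$.
Put
\[
N'=\op{Ext}_jN\cup_{N_j\times S^1}W.
\]
This manifold is obtained from $N$ by knot surgeries, and fewer colors occur in it.
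It is good by Lemma \ref{lem: decorated gluing}.
By Lemma \ref{lem: class}, it lies in $\mc C_e$ if $N$ does.
For $i\neq j$, its core $N'_i=\op{Ext}_j(N_i)\cup W_i$ is closed, and lies in $\mc C_d$ by the same lemma.
So we may repeat the argument until no color occurs.
\end{proof}

\section{The Main Theorem}\label{sec: main}

\subsection{Odd Dimensions}
We recall the statement to be proved.

\MainThm*

The remaining ingredient is the existence of fillings.

\begin{theorem}\label{thm: fillings}
For every odd $d\ge1$, every closed member of $\mc C_d$ has a filling in $\mc C_d$.
\end{theorem}

We prove this by induction on $d$.
The key step is the next lemma.
Its proof introduces new colors, but their cores have lower complexity than the manifold being filled.

\begin{lemma}\label{lem: key}
Let $d$ be odd.
If $d\ge3$, assume Theorem \ref{thm: fillings} for $d-2$.
Then every closed aspherical undecorated $d$-manifold $A$ has a filling in $\mc C_d$.
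\end{lemma}
\begin{proof}
If $d=1$, we may assume $A=S^1$.
Let $H$ be a point.
The circle $A_H$ is null-homotopic in $A\times D^2$, so $U(A,H)\cup E$ is a filling.
It can be cut into $I\times P$, $T$ and $E$, so it lies in $\mc C_1$.

Let $d\ge3$.
By Lemma \ref{lem: unfold}, there is a sequence $A=L_0,\dots,L_m$ with $L_{i+1}=(L_i)_{H_i}$ and $L_m=S^1\times Y$.
After cutting and doubling once more along a copy of $Y$, we may assume that the folding map $L_m\to L_{m-1}$ is null-homotopic on each circle $S^1\times\{y\}$.
Put $H_m=\{1\}\times Y$.

Fix $r>d+1$.
Triangulate each $L_i$ so that $H_i$ is a subcomplex, and give $L_i$ the standard decoration.
By Proposition \ref{prop: standard}, $L_i|H_i$ is good, and hence so is $H_i$.
For $i\ge1$, let $L_i'$ be the decorated double of $L_{i-1}|H_{i-1}$.
This is the manifold $L_i$ with a second standard decoration.
Let $L_0'$ be $A$ with the empty decoration.
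By Proposition \ref{prop: standard}(2) and Corollary \ref{cor: drilling}(2), there are good decorated cylinders $Z_i$ with ends $L_i'$ and $L_i$.

The manifold $Z_i\times S^1$ is a collar joining $L_i'\times S^1$ to $L_i\times S^1$, and $U(L_i,H_i)$ joins $L_i\times S^1$ to $L_{i+1}'\times S^1$.
So we have a decoration of
\[
A\times D^2=(Z_0\times S^1)\cup U(L_0,H_0)\cup(Z_1\times S^1)\cup\dots\cup(Z_m\times S^1)\cup(L_m\times D^2).
\]
Replace the last piece by $Y\times E$, and call the result $V$.
This is a knot surgery, by our choice of $L_m$ and Proposition \ref{prop: Bing}.
The new piece is an $F$-bundle over $L_m$, and we decorate it by pulling back the decoration of $L_m$.

The decorated manifold $V$ can be cut into pieces of the forms
\[
Z_i\times S^1,\qquad H_i\times T,\qquad (L_i|H_i)\times P,\qquad (L_m|H_m)\times F.
\]
By Lemmas \ref{lem: class} and \ref{lem: clasp}, pieces of the first two kinds lie in $\mc C_1$, as do their cores.
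A piece of either of the last two kinds is the product of a good decorated $d$-manifold with a good undecorated surface, so it lies in $\mc C_d$.
Each of its cores is the product of a good decorated $(d-2)$-manifold with the same surface, so it lies in $\mc C_{d-2}$.

Hence $V\in\mc C_d$, and every core of $V$ lies in $\mc C_{d-2}$.
The cores are closed because $L_0'$ is undecorated.
By Proposition \ref{prop: eliminate}, further knot surgeries turn $V$ into an undecorated member of $\mc C_d$.
This is the required filling.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: fillings}]
Assume the theorem for all smaller odd numbers.
We show that $R(N)$ has a filling in $\mc C_d$ for every $N\in\mc C_d$, by induction on the rules of Definition \ref{def: class}.
For closed $N$, this is the theorem.

Suppose $N=A\times Y$ is as in (C1).
Then $R(A)$ is closed and aspherical, of odd dimension at most $d$.
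It has a filling $W\in\mc C_d$, by Lemma \ref{lem: key} if its dimension is $d$ and by the induction on $d$ otherwise.
This filling is undecorated, and $W\times R(Y)\in\mc C_d$ is a filling of $R(N)$.

For (C2), take a disjoint union of fillings.
For (C4), note that doubling $N$ along a face does not change $R(N)$.

For (C3), put $L=R(N)$ and let $H'$ be the preimage of $H$.
By \eqref{eq: doubles} and the inductive hypothesis, $L_{H'}=R(N|H)$ has a filling $W'\in\mc C_d$.
By Proposition \ref{prop: Bing},
\[
W=U(L,H')\cup W'
\]
is a filling of $L$, and it can be cut into $W'$, $(L|H')\times P$ and $H'\times T$.
The manifold $L|H'$ is an iterated double of $N|H$, so it lies in $\mc C_d$.
In particular, $H'$ is good.
Lemmas \ref{lem: class} and \ref{lem: clasp} now show that $W\in\mc C_d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Let $n=\dim M$.
If $n=1$, take $X=M$.
Otherwise, use Corollary \ref{cor: drilling} to give $M$ a good decoration with closed cores.
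The cores are good and have odd dimension $n-2$, so they lie in $\mc C_{n-2}$.
By Theorem \ref{thm: fillings} and Proposition \ref{prop: eliminate}, knot surgeries turn $M$ into a good undecorated manifold $X$.
Thus $X$ is aspherical with $\pi_1$-injective boundary.
Lemma \ref{lem: knot surgery} provides the map $g$.
\end{proof}

\subsection{Homology Spheres}
For dimensions divisible by $4$, we need one $4$-dimensional building block.
It is modeled on the link of five tori studied in \cite{Iv,Martelli}, but we give a direct construction.

\begin{lemma}\label{lem: four ball}
There is a good undecorated $4$-manifold with boundary $B$ which has the integral homology of a point.
\end{lemma}
\begin{proof}
Label the vertices of a $4$-simplex by $\Z/5$.
The convex hull of the midpoints of its edges has a vertex $ab$ for each pair $\{a,b\}$.
Two vertices are adjacent when the pairs meet.
For each $a$, the pairs containing $a$ span a tetrahedral facet, and those missing $a$ span an octahedral facet.
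Erect a low pyramid on each octahedron, and let $\Pi$ be the simple polytope dual to the result.
Pairwise intersecting pairs either have a common element or form a triple $ab,bc,ca$.
It follows that the nerve of $\Pi$ is flag, so $\Pi$ is good.

The polytope $\Pi$ has ten facets $ab$ and five disjoint cubical facets $G_a$.
Give the facet $ab$ the label $(a+b)/2\in\Z/5$.
The two facets labeled $a$ are $\{a-1,a+1\}$ and $\{a-2,a+2\}$, and they meet $G_a$ in opposite sides.
The other opposite pairs of sides of $G_a$ have labels $a\pm1$ and $a\pm2$.

Let $\beta$ be a bigon with sides $\beta_0$ and $\beta_1$, decorated by an interior point.
For each $a$, attach $I^2\times\beta$ to $\Pi$ by identifying $I^2\times\beta_0$ with $G_a$, so that $\beta_0$ runs between the sides labeled $a$.
The result $Q$ is a good decorated manifold with one color.
It has five faces $Q_a$, one for each label, and $I^2\times\beta_1$ belongs to $Q_a$.
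Its core consists of five squares, each with its four sides in distinct faces.

We claim that $Q_J=\bigcap_{a\in J}Q_a$ is contractible for every proper subset $J\subset\Z/5$.
This is clear for $Q_\emptyset=Q$.
Otherwise, $Q_J$ is homotopy equivalent to a graph.
The vertices are the nonempty intersections of facets $ab$ with set of labels $J$.
There is one edge, coming from $\beta_1$, for each $a\in J$ such that $J$ contains neither $\{a\pm1\}$ nor $\{a\pm2\}$.
The affine group of $\Z/5$ preserves this description and is transitive on subsets of each size.
So it suffices to list four graphs:
\[
\begin{array}{ll}
J=\{0\}: & (14)-(23),\\
J=\{0,1\}: & (14,34)-(23,34)-(23,02),\\
J=\{0,1,2\}: & (23,34,13)-(14,34,13)-(14,34,04),\\
J=\{0,1,2,3\}: & (14,34,04,24).
\end{array}
\]
Each is a path or a point, which proves the claim.

As long as at least two faces remain, doubling along one of them preserves the property that every proper subfamily of the faces has contractible intersection.
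So doubling $Q$ along four of its faces gives a contractible manifold with boundary $B_0$, with a good decoration.
Each core square is doubled along both sides of at least one opposite pair.
Hence the core of $B_0$ is $\Gamma\times S^1$ for a $1$-manifold $\Gamma$, possibly with boundary.
Replace its tube $\Gamma\times S^1\times D^2$ by $\Gamma\times E$ to obtain $B$.
This manifold is good by Lemma \ref{lem: gluing}.
By Mayer--Vietoris, the map $h$ from the proof of Lemma \ref{lem: knot surgery} induces an isomorphism $H_*(B;\Z)\to H_*(B_0;\Z)$.
\end{proof}

\SphereThm*

\begin{proof}
For odd $n$, apply Theorem \ref{thm: main} to $S^n$.
For $n=4k$, we construct by induction an aspherical manifold $\Sigma^{4k}$ which bounds a smooth homology ball.
Such a manifold is a homology sphere by Poincar\'e duality.
Let $\Sigma^4$ be the double of $B$, which bounds $B\times I$.

Given $\Sigma^{4k}$, apply Theorem \ref{thm: main} to a homology ball which it bounds.
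We obtain a good homology ball $C$ of dimension $4k+1$ with boundary $\Sigma^{4k}$.
Put
\[
\Sigma^{4k+4}=\partial(C\times B)=(\partial C\times B)\cup_{\partial C\times\partial B}(C\times\partial B).
\]
Both pieces are good, so $\Sigma^{4k+4}$ is aspherical.
It bounds the homology ball $C\times B$, with corners rounded.

Finally, let $n\ge5$.
Put $m=n$ if $n$ is odd and $m=n-3$ otherwise.
Let $M_\ell$ be the connected sum of $\ell$ aspherical homology $m$-spheres.
By Grushko's theorem, $\pi_1M_\ell$ needs at least $\ell$ generators.
If $n$ is odd, apply Theorem \ref{thm: main} to $M_\ell$.
Otherwise, in the last step of the induction, take the connected sum of the homology ball with $M_\ell$ before constructing $C$, and note that $\pi_1\partial(C\times B)$ surjects onto $\pi_1C$.
In both cases we obtain an aspherical homology $n$-sphere whose fundamental group surjects onto $\pi_1M_\ell$.
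These groups have unbounded rank, so infinitely many of them are distinct.
\end{proof}

\end{document}
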